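\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathscr O}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cN}{\mathscr N}
\newcommand{\cR}{\mathscr R}
\newcommand{\cH}{\mathscr H}
\newcommand{\fX}{\mathfrak X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\proet}{\text{\rm pro\'et}}
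\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\Rlim}{Rlim}

\begin{document}

\title{Integral $p$-adic Hodge theory without a model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every proper rigid space $X$ over a complete algebraically closed extension of $\Q_p$ we attach a complex over $\Ainf$, built from the sheaf $\cO_X^+$. No formal model is chosen and $X$ may be singular. We prove an almost finiteness theorem for this complex and compare it with \'etale cohomology and with integral forms of Hodge and de Rham cohomology. In the case of good reduction it is almost isomorphic to the prismatic cohomology of any smooth model. As a consequence, the torsion inequality of Bhatt, Morrow and Scholze holds with no assumption on the reduction. The role of a semistable model is taken over by an approximate local uniformization on tame covers.
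\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a complete algebraically closed extension of $\Q_p$ with ring of integers $O$. For a proper rigid space $X$ over $C$ with good reduction, integral $p$-adic Hodge theory is well understood. Bhatt, Morrow and Scholze \cite{BMS} attach to a smooth model a complex over $\Ainf$ which specializes to the \'etale cohomology of $X$ and to the de Rham cohomology of the model. They deduce that the latter has at least as much torsion as the former. \v{C}esnavi\v{c}ius and Koshikawa \cite{CK} extend this to semistable models. For a general $X$, however, no such model is available. Alterations are enough for rational questions, but their degree may be divisible by $p$, and then they lose control of torsion.

H\"ubner's work on the adic tame site \cite{Hue21} suggests another approach: one uses the adic space itself, with its sheaf $\cO^+$, in place of a model. In the discretely ringed setting she shows, assuming resolution of singularities, that $\cO^+$ has the cohomology of a regular compactification. She also shows that its cohomology does not change on passing to the tame site. We carry out this idea in mixed characteristic, with no hypothesis on the existence of models. The differentials of $\cO_X^+$ give sheaves $\Omega^{j,+}$ and an integral de Rham complex $R\Gamma^+_{\dR}(X)$. The prismatic cohomology \cite{BS} of $\cO_X^+$ gives a complex $R\Gamma_\Delta(X)$ over $\Ainf$. These objects are obviously functorial. What is not obvious is that they are finite in any sense, or that a good model computes them.

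The cohomology of $\cO^+$ on rigid spaces has a long history. Bartenwerfer \cite{Bar} and van der Put \cite{vdP} proved that it almost vanishes in positive degrees on polydiscs, and Bartenwerfer showed that it is bounded torsion on smooth affinoids. Merici, R\"ulling and Saito \cite{MRS} use this and tame cohomology to construct lattices, up to bounded torsion, in the cohomology of the structure sheaf. They leave the case of differential forms and de Rham cohomology as a problem. Integral forms were studied by Temkin \cite{Tem16} and H\"ubner \cite{Hue20}, and the prismatic cohomology of a single valuation ring by Bouis \cite{Bou}. The almost finiteness theorems of Scholze \cite{Sch13} and Zavyalov \cite{Zav} concern the \'etale or pro-\'etale cohomology of $\cO^+$, which is a different invariant. Finally, the report \cite{JS} sketches resolution of singularities over fields of large characteristic and mentions a claimed proof in all positive characteristics. We use neither of these.

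Our main result is Theorem~\ref{main}. Let $X$ be any proper rigid space over $C$. Let $\xi$ generate the kernel of $\Ainf\to O$ and let $\mu=[(1,\zeta_p,\zeta_{p^2},\dots)]-1$. Then $R\Gamma_\Delta(X)/\xi$ has a finite filtration by the integral Hodge cohomology complexes of $X$, whose cohomology is almost finitely generated, and
\[
 \varphi^*R\Gamma_\Delta(X)/\xi\cong R\Gamma^+_{\dR}(X),\qquad
 \varphi^*R\Gamma_\Delta(X)[1/\mu]\cong R\Gamma(X_{\et},\Z_p)\otimes\Ainf[1/\mu].
\]
For smooth $X$, inverting $p$ in $R\Gamma^+_{\dR}(X)$ gives the usual de Rham cohomology. If $X$ has a strictly semistable model, $R\Gamma^+_{\dR}(X)$ is almost its log de Rham cohomology. If the model is smooth, $R\Gamma_\Delta(X)$ is almost its prismatic cohomology. As a corollary we obtain, for all $X$, $i$ and $n$,
\[
 \operatorname{length}H^i(X_{\et},\Z_p)/p^n\le\operatorname{length}H^i(R\Gamma^+_{\dR}(X))/p^n
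\]
(see Theorem~\ref{torsion} for a sharper statement). We stress that our finiteness theorem is an almost statement. We do not prove that $R\Gamma_\Delta(X)$ is perfect: the cohomology groups could have infinitely many elementary divisors, of lengths tending to zero.

The core of the argument is to factor, near any point of a smooth $X$, a tame cover $U'$ of a small neighborhood as
\begin{equation}\label{factor}
 U'\longrightarrow W\longrightarrow X,
\end{equation}
where $W$ is defined by equations whose Jacobian divides $p^\delta$ and $\delta>0$ is as small as we wish. In Sections~\ref{prime} and~\ref{unif} we prove the corresponding statement for valuation rings. It rests on the observation that it only depends on the ring modulo a small power of $p$. Modulo such a power, a disc around an algebraic point of minimal degree becomes an affine line over a valuation ring of lower transcendence degree.

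In Section~\ref{disc} we compute the cohomology of $\Omega^{j,+}$ on polydiscs. In Section~\ref{charts} we deduce that $W$ is acyclic up to an error proportional to $\delta$ and independent of the dimension of $W$. Section~\ref{finite} combines this with \eqref{factor} to prove finiteness. The last two sections contain the comparison theorems and the torsion inequality.

\section{Background on integral differentials}

We write valuations additively with $v(p)=1$ and fix a multiplicative system of elements $p^a\in C$, $a\in\Q$. A \emph{valued field} is an extension $K$ of $C$ with a valuation of rank one extending $v$. Its valuation ring is $K^+$. The maximal tame extension of its strict henselization is denoted by $K^t$. The absolute Galois group of $K^t$ is a pro-$p$-group. We call $K$ \emph{tamely closed} if $K=K^t$.

For an $O$-algebra $R$ we write $\Omega^j_R$ for the algebraic K\"ahler differentials over $O$. We will constantly use that
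\begin{equation}\label{flat}
 \text{$\Omega^j_V$ is a torsion free, hence flat, $V$-module}
\end{equation}
for every extension of valuation rings $O\subseteq V$, of any rank (\cite[\S6.5]{GR}, see also \cite[\S4]{Hue20}).

An $O$-module $H$ is \emph{almost zero} if $p^\eps H=0$ for all $\eps>0$. It is \emph{almost finitely generated} if every $p^\eps H$ lies in a finitely generated submodule. The latter modules are stable under subquotients and extensions (\cite[\S2]{Sch13}). A morphism of complexes is an \emph{$a$-isomorphism} if $p^a$ kills the cohomology of its cone.

\begin{lemma}\label{local}
Let $A$ be a local $C$-algebra with residue field $k$, let $k^+\subseteq k$ be a valuation ring extending $O$, and let $A^+$ be its preimage in $A$. Assume $A=A^+[1/p]$. Then the image of $\Omega^j_{A^+}$ in $\Omega^j_A$ is the preimage of $\Omega^j_{k^+}\subseteq\Omega^j_k$.
\end{lemma}

\begin{proof}
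The map $\Omega^j_{A^+}\to\Omega^j_{k^+}$ is surjective. The kernel of $\Omega^j_A\to\Omega^j_k$ is $\m_A\Omega^j_A+d\m_A\wedge\Omega^{j-1}_A$. It comes from $\Omega^j_{A^+}$ because $\m_A\subseteq A^+$ is $p$-divisible.
\end{proof}

Let $X$ be a rigid space over a complete valued field, viewed as an adic space. We denote by $\Omega^{j,+}$ the image of $\Omega^j_{\cO_X^+}$ in $\Omega^j_{\cO_X}$ and set $\Omega^{j,+}_n=\Omega^{j,+}/p^n$. By Lemma~\ref{local} the stalk of $\Omega^{j,+}_n$ at $x$ is $\Omega^j_{k(x)^+}/p^n$. We define
\[
 R\Gamma(X,\widehat\Omega^{j,+})=\Rlim_n R\Gamma(X,\Omega^{j,+}_n),\qquad
 R\Gamma^+_{\dR}(X)=\Rlim_n R\Gamma(X,\Omega^{\bullet,+}_n).
\]
If $X$ has dimension $d$ over $C$, every $k(x)$ has the same completion as a field of transcendence degree at most $d$. Hence $\Omega^{j,+}_n=0$ for $j>d$ by \eqref{flat}.

Assume that $X$ is quasi-compact and separated. Let $q:X\to[X]$ be the map to its Berkovich space, and let $\cH(x)$ be the completed residue field at $x\in[X]$. Whenever $n$ is fixed we write $\cF^j=q_*\Omega^{j,+}_n$.

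\begin{lemma}\label{berk}
The stalk $\cF^j_x$ is almost isomorphic to $\Omega^j_{\cH(x)^+}/p^n$, and $R\Gamma([X],\cF^j)\to R\Gamma(X,\Omega^{j,+}_n)$ is an almost isomorphism.
\end{lemma}

\begin{proof}
The stalk of $Rq_*$ at $x$ is the cohomology of $q^{-1}(x)$, the closure of the rank one point $x$. For $y$ in this closure, $k(x)^+/p^n$ is a localization of $k(y)^+/p^n$ at elements dividing every $p^\eps$. So $\Omega^{j,+}_n$ is almost constant on the irreducible space $q^{-1}(x)$.
\end{proof}

We drop the brackets when we take cohomology of $\cF^j$.

\section{Extensions of prime degree}\label{prime}

The following lemma is a quantitative form of \cite[Proposition~6.3.13]{GR}.

\begin{lemma}\label{mono}
Let $E|K$ be a Galois extension of strictly henselian valued fields of prime degree $\ell$. If $\ell=p$, assume that $K$ is tamely closed. For every $\eps>0$ and every finite subset $\Sigma\subseteq E^+$ there is $z\in E^+$ such that $K^+[z]$ contains $\Sigma$ and $p^\eps E^+$. If $\ell\ne p$, we can achieve $z^\ell\in K$ and $v(z)<\eps$.
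\end{lemma}

\begin{proof}
If the residue degree is $\ell$, then $E^+=K^+[z]$ for any lift $z$ of a generator of the residue field. Otherwise the residue fields agree, so $E^+=K^++\bigcup_\eps p^\eps E^+$. After decreasing $\eps$ we may therefore ignore $\Sigma$.

Suppose the ramification index is $\ell$, as it is when $\ell\neq p$. Choose $z$ with $v(z)\notin v(K^\times)$, taking a Kummer generator if $\ell\ne p$. Scale it by an element of $C$ so that $0<v(z)<\eps/\ell$. The terms of a sum $\sum_{i<\ell}c_iz^i$ with $c_i\in K$ have distinct values. If the sum is integral, then $v(c_i)>-\eps$ for all $i$.

It remains to treat an immediate extension of degree $p$. For $z\in E\setminus K$ the values $v(z-b)$, $b\in K$, are bounded by $v(z-\sigma z)$, where $\sigma$ generates the Galois group. After translating and scaling, we may assume that $v(z)\ge0$ and $v(z-b)\le\eps/p$ for all $b\in K$. Then $v(z-b)\le\eps/p+\min(0,v(b))$. Every element of $E$ has the form $g(z)$ with $\deg g<p$, and $g$ splits over $K$. So $v(g(z))$ exceeds the Gauss valuation of $g$ by at most $\eps$.
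\end{proof}

\begin{corollary}\label{trace}
Let $K$ be a valued field and $E$ a finite \'etale $K$-algebra. Suppose $\omega\in\Omega^j_E$ lies in $\Omega^j_V$ for every extension $V$ of $K^+$ to a factor of $E$. Then $p^\eps\Tr(\omega)\in\Omega^j_{K^+}$ for all $\eps>0$.
\end{corollary}

\begin{proof}
By the last assertion of Lemma~\ref{mono}, the module $\Omega^1_{K^{t+}/K^+}$ is almost zero. By \eqref{flat}, $\Omega^j_{K^+}\otimes K^{t+}\to\Omega^j_{K^{t+}}$ is thus an almost isomorphism. By faithful flatness we may assume $K=K^t$, and by transitivity that $E|K$ is Galois of degree $p$.

Take $z$ as in the lemma. Then $p^{(j+1)\eps}\omega$ comes from $K^+[z]$. The forms on $K^+[z]$ are generated over $\Omega^*_{K^+}$ by the $z^k$ and $z^kdz$. Let $z_i$ be the conjugates of $z$ and treat $T$ as a constant. Then
\[
 \sum_{k\ge0}\Tr(z^kdz)\,T^{k+1}=-\dlog\prod_i(1-z_iT).
\]
The product lies in $1+TK^+[T]$, so all coefficients of this series are integral.
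\end{proof}

\section{Almost uniformization of tamely closed fields}\label{unif}

\begin{definition}
A \emph{system} is an algebra with a presentation
\[
 B=O[x_1,\dots,x_r,y_1,\dots,y_m]/(h_1,\dots,h_m).
\]
Its \emph{Jacobian} is $J=\det(\partial h/\partial y)$. It is \emph{$\delta$-smooth} if $J$ divides $p^\delta$ in the $p$-adic completion $\widehat B$. Its \emph{generic fiber} is the affinoid space of $\widehat B[1/p]$. A \emph{$\delta$-chart} of an $O$-algebra $R$ is a homomorphism from a $\delta$-smooth system to $R$.
\end{definition}

If a system $B$ maps to $R$ and $J$ divides $p^\delta$ in $R$, then $B[w]/(wJ-p^\delta)$ is a $2\delta$-chart of $R$. We need the following form of the implicit function theorem of N\'eron and Tougeron.

\begin{lemma}\label{newton}
Let $h$ and $J$ be as above and $a>2\delta$. Let $x_0,y_0$ be tuples in an $O$-algebra $S$ with $h(x_0,y_0)\in p^aS^m$ and $p^\delta\in J(x_0,y_0)S$. Put $H=(\partial h/\partial y)(x_0,y_0)$. Then
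\[
 h(x_0+p^ax',\,y_0+p^{a-\delta}y')=p^{a-\delta}H\,g(x',y')
\]
for some $g\in S[x',y']^m$ such that $g-y'$ is independent of $y'$ modulo $p^{a-2\delta}$. If $S$ is $p$-complete and torsion free, then for each $x\equiv x_0\bmod p^a$ there is exactly one $y\equiv y_0\bmod p^{a-\delta}$ with $h(x,y)=0$.
\end{lemma}

\begin{proof}
By Taylor expansion the left hand side is $p^{a-\delta}Hy'+p^a(e(x')+p^{a-2\delta}Q(x',y'))$. Let $H'$ be a multiple of the adjugate of $H$ with $HH'=H'H=p^\delta$. Take $g=y'+H'(e+p^{a-2\delta}Q)$. The last assertion follows by successive approximation.
\end{proof}

\begin{definition}
A torsion free $O$-algebra $R$ is \emph{almost uniformizable} if the following holds. Let $z$ be a finite tuple in $R$ and $b$ a finite tuple of polynomials over $O$ with $b(z)=0$. Then for all $N,\delta>0$ there are a $\delta$-chart $B\to R$ and a tuple $z_B$ in $B$ mapping to $z$ such that $b(z_B)\equiv0\bmod p^NB$.
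\end{definition}

\begin{lemma}\label{ascent}
\begin{enumerate}
\item Almost uniformizability passes to filtered colimits, polynomial rings, \'etale algebras and localizations.
\item Let $K$ be a valued field with $K^+$ almost uniformizable. Then $E^+$ is almost uniformizable for every algebraic extension $E$ of $K^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case of colimits is clear. Let $R'=R[x,y]/(h)$ with as many equations as variables $y$. Finitely many elements and relations in $R'$ are described by finitely many elements and relations in $R$. Lifting these to a chart $B$ of $R$, we obtain a system $B[x,y]/(h_B)\to R'$ in which the given relations hold modulo $p^N$. Its Jacobian is the product of that of $B$ with $\det(\partial h_B/\partial y)$. This proves (1).

For (2), we may by (1) pass to the strict henselization and to filtered unions. So it suffices to show that the property ascends in an extension $E|K$ as in Lemma~\ref{mono}. The given elements lie in a subring $K^+[z]=K^+[T]/(h)$ containing $p^\eps E^+$. As before we obtain $B'=B[T]/(h_B)\to E^+$, where $B$ is a $\delta$-chart of $K^+$.

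We claim that $dh$ is not divisible by any $s\in E^+$ with $v(s)>2\eps$ in the torsion free module
\[
 M=(\Omega^1_{K^+}\otimes E^+)\oplus E^+dT.
\]
Suppose $dh=se$. The class of $e$ in $M/dh=\Omega^1_{K^+[z]}\otimes E^+$ has annihilator $(s)$. By \eqref{flat} it maps to zero in $\Omega^1_{E^+}$. On the other hand, $c\mapsto p^\eps d(p^\eps c)$ is a derivation $E^+\to M/dh$. It provides a map $\Omega^1_{E^+}\to M/dh$ whose composite with $M/dh\to\Omega^1_{E^+}$ is $p^{2\eps}$. Hence $p^{2\eps}$ kills the class of $e$, which proves the claim.

The free module $((\Omega^1_B\otimes E^+)/\mathrm{torsion})\oplus E^+dT$ maps to $M$, so the same bound holds for $dh_B$ in it. It follows that some maximal minor of the full Jacobian matrix of $B'$ has value at most $\delta+2\eps$ in $E^+$. We relabel the variables so that this minor becomes the Jacobian of $B'$. Since $\delta$ and $\eps$ are arbitrary, we are done.
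\end{proof}

The next lemma is an approximate version of the lifting step in the proof of Popescu's theorem (see the chapter on smoothing ring maps in \cite{Stacks}).

\begin{lemma}\label{deform}
Let $R,R'$ be torsion free $O$-algebras with $R/p^a\cong R'/p^a$ for some $a>0$. Assume that $p$ lies in the Jacobson radical of $R$. If $R'$ is almost uniformizable, so is $R$.
\end{lemma}

\begin{proof}
We first show that, for every $\delta<a$, any map $O[z]/(f)\to R/p^a$ from a finitely presented algebra factors through $S/p^a$ for a $\delta$-chart $S\to R$. Lift $z$ to $R'$, write $f(z)=p^aw$, and apply the definition to $(z,w)$. This gives a factorization through $S'/p^a$ for a $\delta$-chart $S'=O[x,y]/(h)$ of $R'$. Lift the images of $x,y$ from $R/p^a$ to $R$. There $h$ becomes divisible by $p^a$. So $S=O[x,e,y]/(h-p^ae)$, with new variables $e$, is a $\delta$-chart of $R$ as required.

Now let $b(z)=0$ in $R$. We show that if the defining condition holds for $N$ and all $\delta$, then it holds for $N+a/2$ and all $\delta$. For $N=0$ a polynomial ring will do.

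Put $\delta_0=a/4$. Take a $\delta_0$-chart $B=O[x,y]/(h)$ with $b(z_B)=p^Nb'$. Since $R$ is torsion free, $b'$ maps to zero in $R$. Apply the first paragraph to $B/(b')\to R/p^a$. We get a $\delta$-chart $S$ and tuples $x_0,y_0$ in $S$ on which $h$ and $b'$ vanish modulo $p^a$. In $R$ they are congruent to $x,y$ modulo $p^a$. After inverting an element of $1+p^{a-\delta_0}S$, the element $J(x_0,y_0)$ divides $p^{\delta_0}$.

With $g$ as in Lemma~\ref{newton}, the system $B'=S[x',y']/(g)$ is $\delta$-smooth. The substitution in that lemma defines a map $B\to B'$. The map $B\to R$ extends to $B'$ by $x'\mapsto(x-x_0)/p^a$ and $y'\mapsto(y-y_0)/p^{a-\delta_0}$, because $p^{a-\delta_0}H$ is injective on $R^m$. Finally, $b'$ is divisible by $p^{a-\delta_0}$ in $B'$.
\end{proof}

\begin{theorem}\label{uniformization}
Let $L$ be a tamely closed valued field of finite transcendence degree over $C$. Then $L^+$ is almost uniformizable.
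\end{theorem}

\begin{proof}
We use induction on the transcendence degree, the case $L=C$ being trivial. Choose a relatively algebraically closed subfield $K\subseteq L$ containing $C$ over which $L$ has transcendence degree one. The field $K$ and its finite extensions are tamely closed, so the induction hypothesis applies to them. By Lemma~\ref{ascent}~(2) it suffices to find $t\in L\setminus K$ such that $K(t)^+$ is almost uniformizable.

If some $t\in L^+$ has transcendental residue over $K$, then $K(t)^+$ is a localization of $K^+[t]$. If some $t$ has value outside $\Q\cdot v(K^\times)$, then $K(t)^+$ is a localization of the filtered union of the rings
\[
 K^+[t/c_1,c_2/t]\cong K^+[x,y]/(xy-c_2/c_1),
\]
where $c_i\in C$ and $v(c_1)<v(t)<v(c_2)$. The Jacobian $x$ has arbitrarily small value, so the proof of Lemma~\ref{ascent}~(1) applies.

In the remaining case take any $t\in L\setminus K$ and extend $v$ to $\bar L$. Then $\bar K(t)|\bar K$ is immediate, so $v(t-\bar K)$ has no maximum. Put $D_\rho=\{\alpha\in\bar K\mid v(t-\alpha)\ge\rho\}$. Let finitely many nonzero $z_i\in K(t)^+$ be given. There is a compact interval of positive length on which $D_\rho$ is nonempty and contains no zero or pole of the $z_i$. The least degree over $K$ of a point of $D_\rho$ is monotone in $\rho$, hence constant on some subinterval $[\rho-a,\rho]$ with $a>0$. Choose $\alpha\in D_\rho$ of this degree, with minimal polynomial $\phi$.

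Let $w$ be the Gauss valuation on $\bar K[t]$ with center $\alpha$ and $w(t-\alpha)=\rho$. Decreasing $\rho$ and $a$ slightly, we may assume $w(\phi)\in\Q$. Put
\[
 u=\phi/p^{w(\phi)},\qquad T=\{f\in K[t]\mid w(f)\ge0\}\subseteq K(t)^+.
\]
If $f$ has no root in $D_{\rho-a}$, then factoring it gives
\begin{equation}\label{const}
 w(f/f(\alpha)-1)\ge a.
\end{equation}
This applies to all nonzero $f\in K[t]$ with $\deg f<\deg\phi$. Let $\sigma:K(\alpha)\to K[t]$ be the inverse of evaluation at $\alpha$ on polynomials of degree less than $\deg\phi$. Every $f\in K[t]$ is uniquely a sum $\sum\sigma(c_i)u^i$. The residue of $u$ for $w$ is transcendental since $u(\alpha)=0$. Together with \eqref{const} this gives $w(f)=\min v(c_i)$. (This is the theory of minimal pairs, see \cite{APZ}.) Thus $T=\bigoplus\sigma(K(\alpha)^+)u^i$. Again by \eqref{const}, $\sigma$ is multiplicative on $K(\alpha)^+$ modulo $p^aT$. We conclude that
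\[
 T/p^a\cong K(\alpha)^+[u]/p^a.
\]
By induction and Lemma~\ref{deform}, the subring $T_1=(1+p^aT)^{-1}T$ of $K(t)^+$ is almost uniformizable.

Write $z_i=f/g$ with $f,g$ coprime and multiply both by $\sigma(g(\alpha)^{-1})$. By \eqref{const} the new denominator lies in $1+p^aT$, and the new numerator has $w$-value $v(z_i)\ge0$. So $z_i\in T_1$, which finishes the proof.
\end{proof}

\section{Cohomology of polydiscs}\label{disc}

\begin{proposition}\label{onedisc}
Let $L$ be a complete valued field, $V=L^+$, and $Z$ the adic closed unit disc over $L$. Then $\Omega^j_{V[t]}/p^n\to R\Gamma(Z,\Omega^{j,+}_n)$ is an almost isomorphism.
\end{proposition}

\begin{proof}
We identify $Z$ with the space of valuation rings of $L(t)$ that extend $V$ and contain $t$. A classical point $P$ corresponds to the preimage of $L(P)^+$ in the algebraic local ring $\cO_P$. Let $\cR\subseteq L(t)$ be the sheaf whose stalks are these valuation rings, and put $\cN=\Omega^j_\cR$. This is a subsheaf of the constant sheaf $\Omega^j_{L(t)}$, and $\cN/p^n=\Omega^{j,+}_n$. The space $Z$ is spectral of dimension one. So $H^i(Z,-)=0$ for $i\ge2$ (\cite[Tag 0A3G]{Stacks}).

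We first show that $H^1(Z,\cR)$ is almost zero. Consider
\[
 0\to\cR[1/p]\to L(t)\to\bigoplus_PL(t)/\cO_P\to0.
\]
Partial fractions and the contractibility of $[Z]$ give $H^1(Z,\cR[1/p])=0$. So $H^1(Z,\cR)$ is torsion. By \cite[Theorem~3.15]{vdP}, $H^1(Z,\cO^+)$ is almost zero. Hence $V[t]\to H^0(Z,\cR/p)$ is almost surjective, and the torsion of $H^1(Z,\cR)$ is almost zero.

Let $\cG\supseteq\cN$ be the $\cR$-submodule of $\Omega^j_{L(t)}$ generated by all $\dlog f_1\wedge\dots\wedge\dlog f_j$ with $f_i\in L(t)^\times$. It is a quotient of a free $\cR$-module and $H^1$ is right exact. So $H^1(Z,\cG)$ is almost zero.

Next we compare $\cN$ and $\cG$. At a non-classical point $z$, every $f\in L(t)^\times$ is a constant multiple of an element of $\cR_z$ dividing $p^\eps$. Therefore $\cG_z/\cN_z$ is almost zero. Let $P$ be classical with uniformizer $s$. Applying the same remark to $L(P)$ and using Lemma~\ref{local}, we see that $\cG_P$ is almost equal to the module of forms
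\begin{equation}\label{logform}
 \alpha+\dlog s\wedge\beta,\qquad \alpha,\beta\text{ regular at }P,\quad\alpha|_P,\ \beta|_P\in\Omega^*_{L(P)^+}.
\end{equation}
In this module $\cN_P$ is defined by $\beta|_P=0$. Taking residues thus gives an almost exact sequence
\[
 0\to\cN\to\cG\to\bigoplus_P\Omega^{j-1}_{L(P)^+}\to0.
\]

We claim that the residue map is almost surjective on global sections. The argument is modeled on the transfer in Milnor $K$-theory. Let $L'=L(P)$, let $c\in L'$ be the value of $t$, and let $\eta\in\Omega^{j-1}_{L'^+}$. The form $\dlog(t-c)\wedge\eta$ is a global section of $\cG$ on the disc over $L'$. Let $\omega$ be its trace to $L(t)$. It has residue $\eta$ at $P$ and no other residue on $Z$. At non-classical points $\omega$ almost lies in $\cG$, by Corollary~\ref{trace} applied to the rank one generalization. At a classical point $Q$ the extension $\cO_Q\to\cO_Q\otimes_LL'$ is finite \'etale. So the trace commutes with the decomposition \eqref{logform} and with restriction to $Q$, and we apply Corollary~\ref{trace} to $L(Q)$. This proves the claim. Consequently, $H^1(Z,\cN)$ is almost zero.

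It remains to compute $H^0(Z,\cN)$. The $V$-module $M=\Omega^j_V\oplus\Omega^{j-1}_Vdt$ is flat. A global section of $\cN$ has no poles on $Z$ and is integral at the Gauss point. So it lies in $M\otimes\cR(Z)$, and $H^0(Z,\cN)=M\otimes\cR(Z)$. Since $\cR(Z)/p^n=V[t]/p^n$ and $\cN$ is torsion free, the result follows.
\end{proof}

\begin{corollary}\label{polydisc}
For the closed unit polydisc $\D^r$ over $C$, the map $\Omega^j_{O[x_1,\dots,x_r]}/p^n\to R\Gamma(\D^r,\cF^j)$ is an almost isomorphism.
\end{corollary}

\begin{proof}
Let $\pi:[\D^r]\to[\D^{r-1}]$ be the projection. By proper base change, Lemma~\ref{berk} and Proposition~\ref{onedisc}, the map $\cF^j[x_r]\oplus\cF^{j-1}[x_r]dx_r\to R\pi_*\cF^j$ is an almost isomorphism. Cohomology of compact spaces commutes with direct sums, and we conclude by induction.
\end{proof}

\section{Comparison with models}\label{charts}

\begin{proposition}\label{acyclic}
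Let $B=O[x,y]/(h)$ be a $\delta$-smooth system with generic fiber $W$. For all $n$ and all $a>(4j+4)\delta$ the map
\[
 B\otimes_{O[x]}\Omega^j_{O[x]}/p^n\longrightarrow R\Gamma(W,\cF^j)
\]
is an $a$-isomorphism.
\end{proposition}

\begin{proof}
We first embed $W$ in a finite flat cover of $\D^r$. Let $e\geq1$ bound the degrees of the $h_i$ and let $\eps>0$. Choose $k$ so large that $N=(k-e)\eps>n+2\delta$. By Lemma~\ref{newton}, replacing $h_i$ by $h_i+p^Ny_i^k$ changes $W$ only by an isomorphism over $\D^r$ which is the identity on coordinates modulo $p^n$. We make this replacement. Then
\[
 g_i(x,u)=p^{e\eps}h_i(x,p^{-\eps}u)
\]
has coefficients in $O$ and equals $u_i^k$ plus terms of lower degree in $u$. So $B_0=O[x,u]/(g)$ is finite free over $O[x]$. Let $J_0$ be its Jacobian and $f:W_0\to\D^r$ its generic fiber. Then $W\subseteq W_0$ is defined by $v(u_i)\ge\eps$, with $u=p^\eps y$.

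We claim that $J_0^{2j+2}$ almost kills the kernel and cokernel of
\begin{equation}\label{finitecover}
 B_0\otimes_{O[x]}\cF^j_{\D^r}\longrightarrow f_*\cF^j_{W_0}.
\end{equation}
Fix $z\in[\D^r]$ and put $V=\cH(z)^+$ and $R=B_0\otimes_{O[x]}V$. Let $\tilde R$ be the product of the rings $\cH(z')^+$ for $z'$ over $z$. By Tate's theorem \cite[Appendix]{MR}, $\Tr_{R/V}=J_0\lambda$ for a generator $\lambda$ of the $R$-module $\operatorname{Hom}_V(R,V)$. This has two consequences. First, $J_0$ multiplies every integral element of $R[1/p]$ into $R$. Second, $J_0$ kills the nilradical of $R[1/p]$, so $J_0^2$ vanishes on each non-reduced local factor. Therefore $R\to\tilde R$ has an inverse up to multiplication by $J_0^2$. Moreover, $J_0$ kills $\Omega^1_{R/V}$. If $b\in\tilde R$ and $J_0b$ is the image of $c\in R$, then $J_0^2db=J_0dc-bJ_0dJ_0=0$ in $\Omega^1_{\tilde R/V}$. Hence the injection $\tilde R\otimes\Omega^j_V\to\Omega^j_{\tilde R}$ has an inverse up to $J_0^{2j}$. The claim follows.

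For a $B_0$-module or a sheaf of $B_0$-modules $M$, let $K(M)$ be the Koszul complex of $M[y]$ on the $m$ elements $p^\eps y_i-u_i$. Consider
\[
 K(B_0\otimes\Omega^j_{O[x]}/p^n)\longrightarrow R\Gamma(W_0,K(\cF^j))\longrightarrow R\Gamma(W,\cF^j).
\]
In what follows, $c$ denotes constants which do not depend on $\eps$ or $k$. In the ring
\[
 H_0K(B_0/p^n)=O[x,y]/(p^{e\eps}h,p^n)
\]
the element $J_0=p^{(e-1)m\eps}J$ divides $p^{\delta+c\eps}$. Let $M$ be the kernel or the cokernel of \eqref{finitecover}. The hypercohomology of $K(M)$ is a module over this ring and is almost killed by $J_0^{2j+2}$. By Corollary~\ref{polydisc}, the first arrow is thus a $((4j+4)\delta+c\eps)$-isomorphism.

For the second arrow we look at a point of $[W_0]$ with valuation ring $V'$. If $v(u_i)\ge\eps$, the map $V'[y_i]/(p^\eps y_i-u_i)\to V'$ is surjective with kernel killed by $p^\eps$. If $v(u_i)<\eps$, then $p^\eps y_i-u_i$ is $u_i$ times a unit modulo $p^n$, so $p^\eps$ kills the Koszul homology. Taking tensor products over $i$, we see that the second arrow is a $c\eps$-isomorphism.

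The source of the composite lives in degrees $\le0$ and its target in degrees $\ge0$. Moreover, $H_0K(B_0/p^n)\to B/p^n$ is surjective with kernel killed by $p^{e\eps}$. It remains to choose $\eps$ small enough.
\end{proof}

Every affinoid which is \'etale over a polydisc is the generic fiber of a $\delta$-smooth system for some $\delta$. This follows from \cite[Proposition~1.7.1]{Hub}, where Lemma~\ref{newton} allows us to replace power series by polynomials.

\begin{corollary}\label{rational}
For $X$ smooth and proper over $C$ we have $R\Gamma(X,\widehat\Omega^{j,+})[1/p]\cong R\Gamma(X,\Omega^j_X)$ and $R\Gamma^+_{\dR}(X)[1/p]\cong R\Gamma_{\dR}(X)$.
\end{corollary}

\begin{proof}
For affinoid $U$, the universal property of continuous differentials gives natural maps $\Omega^j_X(U)\to R\Gamma(U,\widehat\Omega^{j,+})[1/p]$ compatible with $d$. They are isomorphisms if $U$ is \'etale over a polydisc, since the bound in Proposition~\ref{acyclic} does not depend on $n$. Now cover $X$ by finitely many such $U$.
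\end{proof}

\begin{corollary}\label{semistable}
Let $\fX$ be a proper formal $O$-scheme with generic fiber $X$. Assume that it is Zariski locally \'etale over $O[x_0,\dots,x_d]/(x_0\cdots x_r-p^b)$ for a fixed $b>0$. Then the cohomology of $\Omega^j_{\fX,\log}$ is almost isomorphic to $R\Gamma(X,\widehat\Omega^{j,+})$, and the log de Rham cohomology of $\fX$ is almost isomorphic to $R\Gamma^+_{\dR}(X)$.
\end{corollary}

\begin{proof}
For a unit $f$ on an open subset of $X$, the form $\dlog f$ almost lies in $\Omega^{1,+}$. This defines the comparison maps in the almost category. The edgewise subdivision of the dual complex gives a toroidal modification $\fX_e\to\fX$ of the same type, with $b$ replaced by $\delta=b/e$. It does not change the cohomology of $\Omega^j_{\log}/p^n$ (\cite{KKMS}). Small affine opens of $\fX_e$ are completions of $\delta$-smooth systems with free variables $x_1,\dots,x_d$, because $x_1\cdots x_r$ divides $p^\delta$. On them $p^\delta\Omega^j_{\log}$ lies in the span of the $dx_I$. By Proposition~\ref{acyclic}, the comparison map modulo $p^n$ is a $c\delta$-isomorphism, with $c$ depending only on $d$. Now let $e$ tend to infinity.
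\end{proof}

\section{Finiteness}\label{finite}

Call a map of $O$-modules \emph{$\delta$-finite} if $p^\delta$ times its image lies in a finitely generated submodule. Given a sheaf, call an inclusion $U_1\subseteq U$ \emph{$\delta$-small} if restriction is $\delta$-finite on $H^0$ and is killed by $p^\delta$ on $H^i$ for $i>0$.

\begin{proposition}\label{small}
Let $X$ be smooth and proper over $C$ and $\delta>0$. Every neighborhood $U$ of a point $z\in[X]$ contains a neighborhood $U_1$ of $z$ such that $U_1\subseteq U$ is $\delta$-small for $\cF^j$.
\end{proposition}

\begin{proof}
It suffices to prove this with $\delta$ multiplied by a constant depending only on $j$. We may assume that $U$ is the generic fiber of a $c$-smooth system $O[x_1,\dots,x_d,y]/(h)$ for some $c$. As $X$ is proper, $z$ is an interior point of the affinoid $U$ (\cite[\S2.5]{Ber90}). After a translation, all coordinates therefore have value at least $\gamma$ at $z$, for some $\gamma>0$. Fix $N>2c$.

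Let $L$ be the tame closure of the subfield of $\cH(z)$ generated by the coordinates. Apply Theorem~\ref{uniformization} to the values of $p^{-\gamma}x$ and $p^{-\gamma}y$. We obtain a $\delta$-chart $B=O[s]/(g)\to L^+$ and tuples $x_0,y_0$ in $p^\gamma B$ which map to $x(z),y(z)$ and satisfy $h(x_0,y_0)\equiv0\bmod p^{N+1}$.

We enlarge the generic fiber of $B$ slightly. Substitute $s=p^{-\eps}s'$ in $g$ and clear denominators. For small $\eps$ the resulting system is $2\delta$-smooth. On its generic fiber $W_1$, the functions $x_0$, $y_0$ and $p^{-N}h(x_0,y_0)$ are still power-bounded. Put $W=W_1\times\D^d$, with coordinates $x'$ on the second factor. Lemma~\ref{newton} gives a morphism $\psi:W\to U$ with $x=x_0+p^Nx'$ and $y\equiv y_0\bmod p^{N-c}$.

The values of $s'$ lie in the maximal ideal of a finite tame extension $L'$ of $\cH(z)$. By \cite[Theorem~3.4.1]{Ber93} there are an affinoid neighborhood $U_1$ of $z$ and a finite \'etale map $\pi:U'\to U_1$ with a single point $z'$ over $z$ and $\cH(z')=L'$. Approximate the values of $s'$ by functions near $z'$, shrink $U_1$, and correct the approximation by Lemma~\ref{newton}. We obtain a morphism $U'\to W_1$. If the approximation is close enough and $U_1$ is small enough, then on $U'$ the $s'$ are topologically nilpotent and $(x_0,y_0)\equiv(x,y)\bmod p^{N+1}$. Setting $x'=(x-x_0)/p^N$ gives a morphism $\tau:U'\to W$. By uniqueness in Lemma~\ref{newton}, we have $\psi\tau=\pi$. This is the factorization \eqref{factor}.

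By Proposition~\ref{acyclic}, $p^{(8j+9)\delta}$ kills $H^i(W,\cF^j)$ for $i>0$, and it multiplies $H^0(W,\cF^j)$ into the span of the monomial forms in the coordinates. All coordinates are topologically nilpotent on $U'$. So only finitely many of these forms are nonzero on $U'$ modulo $p^n$.

It remains to return from $U'$ to $U_1$. As $L'|\cH(z)$ is tame, the trace $L'^+\to\cH(z)^+$ is surjective. After shrinking $U_1$ we thus find $b\in\cO^+(U')$ with $\Tr(b)=p^\delta$. By Lemma~\ref{local} and Corollary~\ref{trace}, the formula $\omega\mapsto p^\delta\Tr(b\omega)$ defines a map $\pi_*\Omega^{j,+}\to\Omega^{j,+}$. Its composite with $\pi^*$ is $p^{2\delta}$. Hence $p^{2\delta}$ times the restriction from $U$ to $U_1$ factors through $\tau^*$, and $U_1\subseteq U$ is $(8j+11)\delta$-small.
\end{proof}

The following is a variant of Wilder's theorem on cohomologically locally connected spaces. Compare the Cartan--Serre argument in \cite[\S5]{Sch13}.

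\begin{lemma}\label{wilder}
Let $\cF$ be a sheaf of $O$-modules on a compact Hausdorff space $Y$. Assume that for every $\delta>0$, every neighborhood of a point contains a $\delta$-small neighborhood of that point. Then all $H^i(Y,\cF)$ are almost finitely generated.
\end{lemma}

\begin{proof}
Let $(U_\alpha)$ be a finite open covering and choose a closed covering by sets $A_\alpha\subseteq U_\alpha$. For $y\in Y$ choose an open neighborhood $N_y$ which is $\delta$-small in $\bigcap_{y\in A_\alpha}U_\alpha$ and meets only those $A_\alpha$ that contain $y$. Let $(U'_\beta)$ be a finite star refinement of $(N_y)$, and choose $\tau(\beta)$ such that $U'_\beta$ meets $A_{\tau(\beta)}$. If an intersection $U'_I$ is nonempty, all $U'_\beta$ with $\beta\in I$ lie in a single $N_y$. So $U'_I\subseteq U_{\tau(I)}$, and this inclusion is $\delta$-small.

The \v{C}ech spectral sequences of the two coverings define filtrations $F^a$ and $F'^a$ on $H^i=H^i(Y,\cF)$. By the above, $p^\delta F^a\subseteq F'^{a+1}$ for $a<i$. After $i$ such refinements, all of $p^{i\delta}H^i$ is represented by \v{C}ech cocycles with values in $\cF$. One more refinement is $\delta$-finite on these cochains. So $p^{(i+1)\delta}H^i$ is a subquotient of a finitely generated module. As $\delta$ is arbitrary, the lemma follows.
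\end{proof}

\begin{theorem}\label{finiteness}
Let $X$ be a proper rigid space over $C$. The cohomology groups of $R\Gamma(X,\Omega^{j,+}_n)$, $R\Gamma(X,\widehat\Omega^{j,+})$ and $R\Gamma^+_{\dR}(X)$ are almost finitely generated.
\end{theorem}

\begin{proof}
We begin with $\Omega^{j,+}_n$. For smooth $X$ combine Proposition~\ref{small} with Lemma~\ref{wilder}. In general, the description of the stalks shows that $\Omega^{j,+}_n$ restricts to the corresponding sheaf on any Zariski closed subspace. So we may assume that $X$ is reduced. By resolution in characteristic zero \cite{Tem12}, there is a proper map $X'\to X$ with $X'$ smooth which is an isomorphism outside Zariski closed subspaces $Z'$ and $Z$ of smaller dimension. The complements have the same compactly supported cohomology with coefficients in $\cF^j$. We conclude by the long exact sequences of the two pairs and induction on the dimension.

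Now let $H$ be a cohomology group of one of the completed complexes. It is derived $p$-complete and $H/p$ is almost finitely generated. For $\eps<1$ there is thus a quotient $Q$ of $H$ by a finitely generated submodule with $p^\eps Q=pQ$. The module $p^\eps Q$ is derived complete and divisible by $p^{1-\eps}$. Hence it is zero.
\end{proof}

\section{Prismatic cohomology}

Put $\nu=\varphi^{-1}(\mu)$ and $\xi=\mu/\nu$, so that $\Ainf/\xi=O$. Almost mathematics over $\Ainf$ refers to the Teichm\"uller lifts of the maximal ideal $\m^\flat$ of $O^\flat$. Quotients of complexes are derived. For an $O$-algebra $R$, let $\Delta_R$ be the derived prismatic cohomology of its $p$-completion relative to $(\Ainf,\xi)$ (\cite[\S7.2]{BS}).

We recall the results of Bouis \cite{Bou}. Let $O\subseteq V$ be an extension of valuation rings. Then $V$ is $p$-Cartier smooth over $O$. In particular, its cotangent complex modulo $p$ is a flat module in degree zero. Moreover, $\varphi^*\Delta_V/\xi$ is the $p$-completed de Rham complex of $V$, and Frobenius induces isomorphisms
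\begin{equation}\label{nygaard}
 \tau^{\le i}\mathcal N^{\ge i}\varphi^*\Delta_V\cong\tau^{\le i}\xi^i\Delta_V,
\end{equation}
where $\mathcal N^{\ge i}$ is the Nygaard filtration.

\begin{definition}
For a rigid space $X$ over $C$, let $\Delta_X$ be the $(p,\xi)$-completed sheafification of $U\mapsto\Delta_{\cO^+(U)}$. We set $R\Gamma_\Delta(X)=R\Gamma(X,\Delta_X)$.
\end{definition}

Modulo $(p^n,\xi^n)$, the stalk of $\Delta_X$ at $x$ is $\Delta_{k(x)^+}$. The complex $R\Gamma_\Delta(X)$ is functorial in $X$ and carries a Frobenius.

\begin{theorem}\label{main}
Let $X$ be a proper rigid space of dimension $d$ over $C$.
\begin{enumerate}
\item $R\Gamma_\Delta(X)/\xi$ has a finite filtration with graded pieces $R\Gamma(X,\widehat\Omega^{j,+})[-j]$, $0\le j\le d$. Its cohomology is almost finitely generated.
\item $\varphi^*R\Gamma_\Delta(X)/\xi\cong R\Gamma^+_{\dR}(X)$.
\item Frobenius $\varphi^*R\Gamma_\Delta(X)\to R\Gamma_\Delta(X)$ has an inverse up to $\xi^d$.
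\item There are natural maps
\[
 R\Gamma_\Delta(X)\longrightarrow R\Gamma(X_{\proet},\mathbb A_{\mathrm{inf}})\longleftarrow R\Gamma(X_{\et},\Z_p)\otimes\Ainf
\]
whose cones have cohomology killed by $\nu^c$, where $c$ depends only on $d$.
\item If $\fX$ is a smooth proper formal model of $X$, then $R\Gamma_\Delta(\fX/\Ainf)\to R\Gamma_\Delta(X)$ is an almost isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
We sheafify the conjugate filtration of $\Delta_R/\xi$, whose graded pieces are shifted exterior powers of the cotangent complex. Modulo $p^n$ we get $\Omega^{j,+}_n[-j]$, as can be checked on stalks. These sheaves vanish for $j>d$. Together with Theorem~\ref{finiteness} this proves (1). In the same way, the de Rham comparison map is an isomorphism on stalks modulo $p^n$, whence (2).

For $V=k(x)^+$, the complex $\Delta_V$ lives in degrees $\le d$. So does $\mathcal N^{\ge d}\varphi^*\Delta_V$, because the $i$-th Nygaard graded piece lives in degrees $\le i$. By \eqref{nygaard}, Frobenius identifies $\mathcal N^{\ge d}\varphi^*\Delta_X$ with $\xi^d\Delta_X$. The inverse of this identification, followed by the map to $\varphi^*\Delta_X$, proves (3).

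For (4), consider the sequence $R\Gamma_\Delta(X)\to(\varphi^{-1})^*R\Gamma_\Delta(X)\to\cdots$ given by Frobenius. By (3), the composite of the first $k$ maps has an inverse up to $(\varphi^{-1}(\xi)\cdots\varphi^{-k}(\xi))^d$, which divides $\nu^d$. All these complexes are bounded in terms of $d$. So the cone of the map from $R\Gamma_\Delta(X)$ to the completed colimit $P$ is killed by a power of $\nu$ depending only on $d$.

For perfectoid $R$ we have $\Delta_R=\Ainf(R)$. This gives the first map in (4), which factors through $P$. Modulo $(p,\xi)$, the map from $P$ is obtained by taking cohomology of a map of sheaves on $X$. Up to almost isomorphism, its stalk at $x$ is
\[
 V_{\mathrm{perfd}}/p\longrightarrow R\Gamma(G,\bar V/p).
\]
Here $V$ is the completion of $k(x)^+$, $G$ is the absolute Galois group of its fraction field, and $\bar V$ is its absolute integral closure. This is an almost isomorphism by arc descent along $V\to\bar V$ (\cite[Corollary~8.11]{BS}). The second map in (4) is an almost isomorphism modulo $(p,\xi)$ by the primitive comparison theorem \cite[Theorem~3.17]{Sch12}. So the maps from $P$ and from $R\Gamma(X_{\et},\Z_p)\otimes\Ainf$ have cones with derived complete, almost zero cohomology. Such modules are killed by $W(\m^\flat)$ (compare \cite[Theorem~5.7]{BMS}), and this ideal contains $\nu$.

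Finally, (5) can be checked modulo $(p,\xi)$ on the graded pieces of the conjugate filtration. There it is Corollary~\ref{semistable}.
\end{proof}

The image of $\nu$ in $O$ is $\zeta_p-1$. So (1) and (4) form an integral Hodge--Tate comparison whose denominators are bounded in terms of the dimension alone.

\section{The torsion inequality}

An almost finitely generated $O$-module $H$ has \emph{elementary divisors} $\gamma_1\ge\gamma_2\ge\dots$ in $[0,\infty]$, tending to zero. For $H=\bigoplus O/p^{\gamma_k}$ they are the given exponents, with $\infty$ for a free summand. They do not increase on passing to a subquotient. The \emph{length} $\sum\gamma_k$ of a torsion module is additive in short exact sequences (\cite[\S2]{Sch13}, \cite[\S6.3]{GR}).

\begin{theorem}\label{torsion}
Let $X$ be a proper rigid space over $C$, and let $\gamma_1\ge\gamma_2\ge\dots$ be the elementary divisors of $H^i(R\Gamma^+_{\dR}(X))$. For $n\ge1$ let $\ell$ be the length of the $\Z_p$-module $H^i(X_{\et},\Z_p)/p^n$. Then
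\[
 \ell\le\sum_{k=1}^{\ell}\min(n,\gamma_k).
\]
\end{theorem}

\begin{proof}
We follow the semicontinuity argument of \cite{BMS}. Put $T=H^i(X_{\et},\Z_p)$ and $N=H^i(\varphi^*R\Gamma_\Delta(X))$. By Theorem~\ref{main}~(2), $N/\xi N$ embeds in $H^i(R\Gamma^+_{\dR}(X))$. By (4), $N[1/\mu]\cong T\otimes\Ainf[1/\mu]$. Let $Q$ be the image of $N$ in $T/p^n\otimes\Ainf[1/\mu]$. Again by (4), it lies between $\mu^c\Lambda$ and $\mu^{-c}\Lambda$, where $\Lambda=T/p^n\otimes\Ainf$.

A composition series of $T/p^n$ induces a filtration of $Q$ whose $\ell$ graded pieces are nonzero bounded $O^\flat$-submodules of $C^\flat$. They have no $\xi$-torsion. So $Q/\xi Q$ is an iterated extension of $\ell$ modules with elementary divisors $1,0,0,\dots$. It has length $\ell$, has at most $\ell$ nonzero elementary divisors, and is killed by $p^n$. Since it is a subquotient of $H^i(R\Gamma^+_{\dR}(X))$, the inequality follows.
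\end{proof}

\begin{corollary}
Let $X$ be smooth and proper over $C$. The number of cyclic factors of the torsion subgroup of $H^i(X_{\et},\Z_p)$ is at most the number of elementary divisors of $H^i(R\Gamma^+_{\dR}(X))$ in $[1,\infty)$. In particular, $H^i(X_{\et},\Z_p)$ is torsion free if the torsion of $H^i(R\Gamma^+_{\dR}(X))$ is killed by $p^a$ for some $a<1$.
\end{corollary}

\begin{proof}
The two modules have the same rank, by Corollary~\ref{rational} and \cite[Theorem~1.7]{BMS}. Theorem~\ref{torsion} for $n=1$ says that $\gamma_k\ge1$ for all $k\le\dim_{\F_p}H^i(X_{\et},\Z_p)/p$.
\end{proof}

\begin{remark}
Let $Z\subseteq X$ be Zariski closed. Taking the fibers of the restriction maps from $X$ to $Z$, we obtain Theorem~\ref{main}~(1)--(4) for the cohomology with compact support of $X\setminus Z$. The proof of Theorem~\ref{torsion} then applies unchanged. By Nagata's theorem this covers every separated scheme of finite type over $C$.
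\end{remark}

\begin{thebibliography}{KKMS}

\bibitem[APZ]{APZ} V.~Alexandru, N.~Popescu, A.~Zaharescu, \emph{A theorem of characterization of residual transcendental extensions of a valuation}, J. Math. Kyoto Univ. 28 (1988).

\bibitem[Bar]{Bar} W.~Bartenwerfer, \emph{Die h\"oheren metrischen Kohomologiegruppen affinoider R\"aume}, Math. Ann. 241 (1979).

\bibitem[Be90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Be93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[Bou]{Bou} T.~Bouis, \emph{Cartier smoothness in prismatic cohomology}, J. Reine Angew. Math. 805 (2023).

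\bibitem[CK]{CK} K.~\v{C}esnavi\v{c}ius, T.~Koshikawa, \emph{The $A_{\mathrm{inf}}$-cohomology in the semistable case}, Compos. Math. 155 (2019).

\bibitem[GR]{GR} O.~Gabber, L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[Hub]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[H\"u20]{Hue20} K.~H\"ubner, \emph{Logarithmic differentials on discretely ringed adic spaces}, arXiv:2009.14128.

\bibitem[H\"u21]{Hue21} K.~H\"ubner, \emph{The adic tame site}, Doc. Math. 26 (2021).

\bibitem[JS]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[MR]{MR} B.~Mazur, L.~Roberts, \emph{Local Euler characteristics}, Invent. Math. 9 (1970).

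\bibitem[MRS]{MRS} A.~Merici, K.~R\"ulling, S.~Saito, \emph{Birational and $\mathbf A^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields}, arXiv:2605.22046.

\bibitem[vdP]{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982).

\bibitem[Sc12]{Sch12} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.

\bibitem[Sc13]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[St]{Stacks} \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Te12]{Tem12} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).

\bibitem[Te16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016.

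\bibitem[Zav]{Zav} B.~Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}, Mem. Eur. Math. Soc. 19 (2025).

\end{thebibliography}

\end{document}
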